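# The classification of nonorientable surfaces with knot group of order two

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify, up to topological isotopy, the locally flat nonorientable surfaces with knot group $\mathbb Z_2$ in any simply connected 4-manifold that is closed or has boundary $S^3$. In the second case the surface may bound any knot. In $S^4$ the isotopy classes correspond bijectively to odd unimodular lattices. This completes the proof that every smooth surface in $S^4$ with cyclic knot group is topologically unknotted. We also compute the topological nonorientable 4-genus of every knot with square-free determinant.

## 1. Introduction

Unless stated otherwise, manifolds and ambient isotopies are topological, and surfaces are compact, connected, properly embedded and locally flat. A *$\mathbb Z_2$-surface* is a nonorientable surface $F$ whose complement has fundamental group $\mathbb Z_2=\mathbb Z/2$. Write $h=\dim H_1(F;\mathbb Z_2)$ for its genus. Write $e$ for its normal Euler number, taken relative to the Seifert framing if $\partial F$ is a knot. A nonorientable surface in $S^4$ is *unknotted* if it is isotopic to a connected sum of the standard projective planes $U_\pm$, where $e(U_\pm)=\mp2$.

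### Previous results

The unknotting problem asks whether a surface in $S^4$ with cyclic knot group is unknotted. For orientable surfaces the answer is yes, by Freedman–Quinn [FQ], Conway–Powell [CP] and Conway [Co]. For $\mathbb Z_2$-surfaces in $S^4$, where $|e|\le 2h$, the following was known.

- After work of Lawson [La], Finashin–Kreck–Viro [FKV] and Kreck [K1], Conway–Orson–Powell [COP] proved unknottedness when $|e|<2h$ or $h\le3$. They proved the analogous uniqueness theorem in $D^4$ for boundary knots of determinant one.
- Pencovitch [Pe] added $h=4,5$, and showed that the last step of their method fails for $h=6,7$.
- Conway–Galvin [CG] realised $N'\oplus\langle1\rangle$, for $N'$ even, positive definite and unimodular, as the intersection form of the double branched cover. This gives knotted, non-smoothable examples for every $h\ge9$.

This left open the genera $6,7,8$, and the case of smooth surfaces with $|e|=2h\ge12$. It was also unknown which forms occur, and whether the form determines the surface.

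### New results

A *lattice* is a finitely generated free abelian group with a nondegenerate symmetric integral form. It is *odd* if some vector has odd square.

**Theorem A.** *The intersection form of the double branched cover gives a bijection from isotopy classes of $\mathbb Z_2$-surfaces in $S^4$ to isometry classes of odd unimodular lattices.*

**Corollary B.**

1. *Every smooth $\mathbb Z_2$-surface in $S^4$ is topologically unknotted. Hence, with [FQ, CP, Co], so is every smooth surface in $S^4$ with cyclic knot group.*
2. *Every $\mathbb Z_2$-surface in $S^4$ with $h\le8$ is unknotted. For $h=9,10,11$ there is exactly one knotted $\mathbb Z_2$-surface for each of $e=\pm2h$.*

Theorem A is a special case of a general classification. Let $X$ be a compact, oriented, simply connected 4-manifold with $\partial X=S^3$. Let $Q=H_2(X)$ be its intersection lattice, of rank $b$. Let $K\subset S^3$ be a knot with double branched cover $Y$. Let $\ell$ be the linking form on $H_1(Y)$, with the sign that makes it the discriminant form of any simply connected filling of $Y$. Define the $\mathbb Q/\mathbb Z$-valued form
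$$\mathcal D=\big(Q/2Q,\ \tfrac12\,a\cdot a'\big)\oplus\big(H_1(Y),\ell\big).$$
A *marked lattice* is an odd lattice $N$ together with an isometry $\eta\colon N^*/N\to\mathcal D$. An isomorphism of marked lattices is an isometry commuting with the markings.

For a $\mathbb Z_2$-surface $F\subset X$ bounded by $K$, with double branched cover $p\colon\Sigma\to X$, put
$$N(F)=\ker\big(p_*\colon H_2(\Sigma)\to H_2(X)\big).$$
Section 2 shows that $N(F)$ is naturally a marked lattice, and that
$$\operatorname{rk}N(F)=b+h,\qquad \sigma(N(F))=\sigma(X)+\sigma(K)-e/2.\tag{1}$$

**Theorem C.** *For every $X$ and $K$, the map $F\mapsto N(F)$ is a bijection from $\mathbb Z_2$-surfaces in $X$ bounded by $K$, up to isotopy rel boundary, to isomorphism classes of marked lattices. The same holds for closed surfaces in closed simply connected 4-manifolds, with the summand $H_1(Y)$ omitted.*

Theorem 4.1 also determines which homeomorphisms between two such surfaces are realised by ambient isotopies.

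**Corollary D.** *In a closed simply connected 4-manifold $X$, a $\mathbb Z_2$-surface is determined up to isotopy by $h$ and $e$, provided that $|\sigma(X)-e/2|<b+h$ and $\max(b,h)\ge3$.*

Let $\gamma_4^{\rm top}(K)\ge1$ be the least genus of a nonorientable surface in $D^4$ bounded by $K$, with no condition on its knot group.

**Corollary E.** *Suppose that $H_1(Y)$ is cyclic of order $n$.*

1. *Then $\gamma_4^{\rm top}(K)\le2$.*
2. *If some generator has self-linking $\pm1/n$, then $\gamma_4^{\rm top}(K)=1$. The converse holds when $n$ is square-free.*

So every knot of determinant one bounds a locally flat Möbius band, and all torus knots and two-bridge knots have $\gamma_4^{\rm top}\le2$. For a prime $q\equiv3\pmod4$, the torus knot $T_{q,q+1}$ has $\gamma_4^{\rm top}=1$, while its smooth nonorientable 4-genus is $(q-1)/2$ by Batson [Ba]. Feller and Golla [FG] had found a gap of one between the two genera for torus knots. They asked whether a torus knot can bound a locally flat Möbius band but no smooth one; see also [BKST].

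### Method

As in [FKV, K1, COP], we glue two surface exteriors together and apply Kreck's modified surgery. There are two new ingredients. We choose the gluing map to match a given isomorphism of lattices. We also replace the normal 1-type by a larger space that records the lattice. The surgery obstruction then lies in the trivial group $L_5(\mathbb Z[\mathbb Z_2])$, so definite forms cause no cancellation problem. The price is a bordism computation, done in Section 3.

For existence we realise the lattice stably and then destabilise, as in [HK, CG]. The algebraic input is a theorem of Nikulin.

## 2. The invariant

Let $G=\{1,T\}$ and $\Lambda=\mathbb Z[G]$. Let $\mathbb Z_\pm$ be $\mathbb Z$ with $T=\pm1$. Every $\Lambda$-module that is finitely generated and free over $\mathbb Z$ is a sum of copies of $\mathbb Z_+$, $\mathbb Z_-$ and $\Lambda$ (Reiner; see [COP, §3.2]).

Let $F\subset X$ be a $\mathbb Z_2$-surface bounded by $K$. It has a normal bundle [FQ, §9.3]. Let $E$ be its exterior and $\widetilde E\subset\Sigma$ the universal cover of $E$. We also regard $F$ as the fixed set of $T$ on the simply connected manifold $\Sigma$. Fix one of the two identifications $\partial\Sigma=Y$ over $S^3$, and put
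$$L=H_2(\Sigma)=H^2(\Sigma,Y),\qquad L^*=H_2(\Sigma,Y)=H^2(\Sigma),\qquad J=\{x\in L^*:Tx=-x\}.$$
The boundary map $\partial$ identifies $L^*/L$ with $H_1(Y)$. This group has odd order, and $T$ acts on it by $-1$.

The transfer $\tau\colon Q\to L$ satisfies $p_*\tau=2$, $\tau p_*=1+T$ and $\tau a\cdot\tau a'=2\,a\cdot a'$. Hence $N=N(F)$ equals $L\cap J$, which has odd index in $J$. Also $\sigma(\Sigma)=\sigma(X)+\sigma(N)$. The signature formula $\sigma(\Sigma)=2\sigma(X)+\sigma(K)-e/2$ [GL, GKS] now gives the second half of (1).

We use Borel cohomology $H^*_G(S;R)=H^*(S_{hG};R)$ with coefficients in a $G$-module $R$. Let $t$ generate $H^1(G;\mathbb Z_2)$, and choose a base point $*\in K$. The reduced cohomology of $\Sigma$ is concentrated in degree 2, and that of $F$ in degree 1. Therefore
$$\begin{aligned}H^n_G(\Sigma;R)&=H^n(G;R)\oplus H^{n-2}(G;L^*\otimes R),\\ H^n_G(F;R)&=H^n(G;R)\oplus\big(H^1(F)\otimes H^{n-1}(G;R)\big).\end{aligned}\tag{2}$$
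In particular, a class in $H^2_G(\Sigma;\mathbb Z_2)$ is determined by its restriction to $*$ and its values on $L$.

The group $H^n(G;\mathbb Z_-)$ is $\mathbb Z_2$ for odd $n$ and zero for even $n$. So restriction in degree 2 is a map
$$\rho\colon J=H^2_G(\Sigma;\mathbb Z_-)\longrightarrow H^2_G(F;\mathbb Z_-)=H^1(F;\mathbb Z_2).$$
The mod 2 reduction $\bar x\in H^2_G(\Sigma;\mathbb Z_2)$ of $x\in J$ restricts on $F$ to $\rho(x)t$. We identify $H^1(F;\mathbb Z_2)$ with $H^1(F,K;\mathbb Z_2)$ and give it its nonsingular cup product form.

The next lemma collects the Smith theory we need.

**Lemma 2.1.**

(a) *$L\cong\mathbb Z_-^h\oplus\Lambda^b$, and $\rho$ is onto with kernel $(1-T)L^*$.*

(b) *For $x,y\in N$ we have $\rho(x)\cdot\rho(y)\equiv x\cdot y\pmod 2$. In particular $N$ is odd.*

(c) *The mod 2 intersection number $u(x)$ of $x\in L$ with $F$ equals $x\cdot Tx$ mod 2.*

(d) *The image of $\pi_2(E)\to L$ is $A:=\ker u$, and $p_*(A)=Q$.*

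*Proof.* (a) Write $L^*\cong\mathbb Z_+^r\oplus\mathbb Z_-^s\oplus\Lambda^k$. The action is free off $F$, so $H^n_G(\Sigma;\mathbb Z_-)\to H^n_G(F;\mathbb Z_-)$ is an isomorphism for $n\ge5$. For $n=5$, (2) gives $r=0$. For $n=6$ it gives an isomorphism
$$\mathbb Z_2^s=J/(1-T)L^*\longrightarrow H^1(F;\mathbb Z_2).$$
Multiplying by the generator of $H^4(G;\mathbb Z)$ shows that this isomorphism is induced by $\rho$. Thus $s=h$. The transfer gives $k=b$, and the module $L^*$ is isomorphic to its dual $L$.

(b), (c) For $\alpha\in H^4_G(\Sigma,Y;\mathbb Z_2)$, the localisation formula [AP] reads
$$\langle\alpha,[\Sigma]\rangle=\big\langle \alpha|_F\,/\,(t^2+w_1(F)t),\,[F]\big\rangle .$$
Since $N=H^2_G(\Sigma,Y;\mathbb Z_-)$, we may take $\alpha=\bar x\bar y$. Its restriction is $\rho(x)\rho(y)t^2$, which proves the congruence in (b). As $N$ has odd index in $J$, the map $\rho|_N$ is onto. As $F$ is nonorientable, it follows that $N$ is odd.

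For (c), let $\alpha$ be the equivariant Steenrod power of $x$, pulled back along $(1,T)\colon\Sigma\to\Sigma\times\Sigma$. Its underlying class is $x\cup Tx$, and its restriction to $F$ is $t^2x|_F$.

(d) We have $H_2(\Sigma,\widetilde E)=\mathbb Z_2$, and the map from $L$ to this group is $u$. This gives the first claim. Next, $H_2(X,E)=\mathbb Z_2$ maps isomorphically to $H_1(E)$, so $H_2(E)\to Q$ is onto. The Hurewicz map $\pi_2(E)\to H_2(E)$ is onto because $H_2(G)=0$. ∎

Part (a) gives the first half of (1).

**The marking.** For $x\in L^*$ put $x^-=(1-T)x/2$. Since $N$ is a $\mathbb Z$-summand of $L$, the map $x\mapsto x^-$ takes $L^*$ onto $N^*$. Its kernel consists of the invariant elements. These lie in $L$, so by Lemma 2.1 the kernel is $(1+T)L=\tau Q$. Thus $N^*/N=L^*/(N+\tau Q)$, and
$$\eta(x^-)=(p_*x\bmod2,\ \partial x)$$
defines an isomorphism $N^*/N\to\mathcal D$. It is an isometry because $x^-\cdot y^-=x\cdot y-\frac12\,p_*x\cdot p_*y$.

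The other identification $\partial\Sigma=Y$ replaces $\eta$ by $-\eta$, which gives an isomorphic marked lattice. So the isomorphism class of $(N,\eta)$ is an invariant of isotopy rel boundary.

The marked lattice recovers all the data above. Indeed, $x\mapsto(p_*x,x^-)$ identifies $L^*$ with
$$\{(a,n)\in Q\oplus N^*:\text{ the first component of }\eta(n)\text{ is }a\bmod 2\}.\tag{3}$$
Here the form is $\frac12a\cdot a'+n\cdot n'$ and $T(a,n)=(a,-n)$. The map $\partial$ is the second component of $\eta(n)$, and $L=\ker\partial$.

**A basis.** The map $u$ vanishes on $(1-T)L$. It is nonzero on $N$ because $N$ is odd. Hence it is nonzero on the summand $\mathbb Z_-^h$, and after changing basis we may write
$$L=\mathbb Z_-e_1\oplus A',\qquad A'=\mathbb Z_-e_2\oplus\dots\oplus\mathbb Z_-e_h\oplus\Lambda f_1\oplus\dots\oplus\Lambda f_b,$$
with $u(e_1)=1$ and $u(A')=0$.

Let $x_1,\dots,x_h\in J=\operatorname{Hom}_G(L,\mathbb Z_-)$ be the coordinates along the $e_i$. Define $\omega\in J$ by $\omega(e_i)=0$ and $\omega(f_j)=(p_*f_j)^2$. Then, for all $z\in L$,
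$$x_1(z)\equiv u(z),\qquad \omega(z)\equiv(p_*z)^2\pmod 2.\tag{4}$$

## 3. A bordism computation

For a $G$-module $V$, let $\mathcal K(V)\to BG$ be the twisted Eilenberg–MacLane fibration with fibre $K(V,2)$. It has a zero section and represents $H^2_G(-;V)$. Each $x\in J$ defines a class $x\in H^2(\mathcal K(L);\mathbb Z_-)$, with mod 2 reduction $\bar x$.

We have $\mathcal K(\mathbb Z_-)=BO(2)$, where $t=w_1$ and the universal class reduces to $w_2$. In particular $Sq^1\bar x=t\bar x$.

Let $\mathrm{Pin}=S^1\cup jS^1\subset S^3$ be the preimage of $O(2)\subset SO(3)$. Then $B\mathrm{Pin}$ is the homotopy fibre of $w_1^2+w_2\colon BO(2)\to K(\mathbb Z_2,2)$. It is also an $\mathbb{RP}^2$-bundle over $BS^3=\mathbb{HP}^\infty$. So its 3-skeleton is $\mathbb{RP}^2$, we have $t^2\ne0$ and $t^3=0$, and $H_4(B\mathrm{Pin};\mathbb Z)=\mathbb Z$.

Define
$$P=\operatorname{hofib}\big(t^2+\bar x_1\colon\mathcal K(L)\to K(\mathbb Z_2,2)\big)=B\mathrm{Pin}\times_{BG}\mathcal K(A').$$
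Then $\pi_1(P)=G$ and $\pi_2(P)=2\mathbb Ze_1\oplus A'=A$. Put $w=\bar\omega\in H^2(P;\mathbb Z_2)$. The fibration $P\to B\mathrm{Pin}$ has fibre $K(A',2)$, and its zero section $s$ satisfies $s^*w=0$.

Let $B\to B\mathrm{STop}$ be the homotopy pullback of $w\colon P\to K(\mathbb Z_2,2)$ along $w_2$. An oriented manifold $M$ with a map to $P$ admits a $B$-structure lifting that map exactly when $w$ pulls back to $w_2(M)$. The map $B\to P$ is an isomorphism on $\pi_1$ and $\pi_2$.

**Proposition 3.1.** *A closed 4-dimensional $B$-manifold is null-bordant if its signature, its Kirby–Siebenmann invariant and its fundamental class in $H_4(P;\mathbb Q)$ all vanish.*

We use the twisted Atiyah–Hirzebruch spectral sequence
$$E^2_{i,j}=H_i(P;\Omega_j^{\rm TopSpin})\Longrightarrow\Omega_{i+j}(B).$$
The coefficients for $j=0,\dots,4$ are $\mathbb Z,\mathbb Z_2,\mathbb Z_2,0,\mathbb Z$, and the last group is detected by the signature. The differential $d_2$ out of row 1 is dual to $Sq^2+w$. Out of row 0 it is reduction mod 2 followed by this dual [Te].

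**Lemma 3.2.** *In the untwisted spectral sequence for $B\mathrm{Pin}$, we have $E^\infty_{2,2}=0$.*

*Proof.* Here $E^2_{2,2}=\mathbb Z_2$. A spin 4-manifold mapping to the 2-skeleton $\mathbb{RP}^2$ represents the element given by the Arf invariant of a regular fibre. It suffices to find one with Arf invariant 1 that bounds over $B\mathrm{Pin}$.

View $\mathbb{RP}^2$ as the space of lines in $\operatorname{Im}\mathbb H$, so that $B\mathrm{Pin}=ES^3\times_{S^3}\mathbb{RP}^2$. Let $\mathbb{RP}^1$ consist of the lines perpendicular to $i$. Give it the spin structure defined by a nonvanishing tangent field $v$. Consider
$$m\colon S^3\times\mathbb{RP}^1\to\mathbb{RP}^2,\qquad m(q,\lambda)=q\lambda q^{-1}.$$
Since $S^3$ is null-homotopic in $ES^3$, this extends to a map $D^4\times\mathbb{RP}^1\to B\mathrm{Pin}$.

Put $q_0=(1-k)/\sqrt2$, so that $q_0jq_0^{-1}=i$. The fibre of $m$ over $\mathbb Ri$ is the torus of points
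$$\big(e^{i\alpha}q_0e^{-i\theta},\ \mathbb Re^{2i\theta}j\big),\qquad(\alpha,\theta)\in\mathbb R^2/\langle(\pi,\pi),(\pi,-\pi)\rangle .$$
The first coordinate equals $(e^{i(\alpha-\theta)}-e^{i(\alpha+\theta)}k)/\sqrt2$. So the fibre is a graph over the Clifford torus, and the two periods are a meridian and a longitude.

Frame its normal bundle by the normal field of the Clifford torus in $S^3$ together with $v$. This induces the spin structure that the torus inherits from $S^3$, in which both curves bound. However, $dm(v)$ is proportional to $e^{2i\alpha}k$, which turns once along each curve. So for the framing pulled back by $m$ both curves are nonbounding, and the Arf invariant is 1. ∎

*Proof of Proposition 3.1.*

**The group $H_4(P;\mathbb Z)$ is torsion-free.** In total degree 4, the Serre spectral sequence of $P\to B\mathrm{Pin}$ has the terms
$$H_4(B\mathrm{Pin})=\mathbb Z,\qquad H_2(\mathbb{RP}^2;A')\subset A',\qquad H_4(K(A',2))_G .$$
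The monomial basis of $H^4(K(A',2))=\operatorname{Sym}^2(A'^*)$ exhibits this module as a sum of copies of $\mathbb Z_+$ and $\Lambda$. The same holds for its dual, so all three terms are torsion-free. No differential hits them: those out of the bottom row vanish because there is a section, and $H_3(B\mathrm{Pin};A')=0$ because there are no 3-cells.

**The term $E^\infty_{3,1}$ vanishes.** We have $H^3(B\mathrm{Pin};\mathbb Z_2)=0$ and $H^1(G;\Lambda/2)=0$. So every nonzero class in $H^3(P;\mathbb Z_2)$ has the form $t\bar x$, where $\bar x$ is a nonzero combination of $\bar x_2,\dots,\bar x_h$.

Restrict to $B\mathrm{Pin}\times_{BG}\mathcal K(\mathbb Z_-^{h-1})$. There $w=0$, and by Leray–Hirsch the mod 2 cohomology is $H^*(B\mathrm{Pin})[\bar x_2,\dots,\bar x_h]$. We compute
$$Sq^2(t\bar x)=t\bar x^2+t^3\bar x=t\bar x^2,\qquad Sq^1(t\bar x^2)=t^2\bar x^2\ne0 .$$
A class with nonzero $Sq^1$ evaluates nontrivially on a Bockstein, hence on the reduction of an integral homology class. So $d_2\colon H_5(P;\mathbb Z)\to H_3(P;\mathbb Z_2)$ is onto.

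**The term $E^\infty_{2,2}$ has order at most 2, and vanishes if $w=0$.** It is a quotient of $H_2(P;\mathbb Z_2)$. The image of $d_2$ dies in it, and so does the image of $s_*$ by Lemma 3.2. Its dual therefore lies in
$$\{z\in H^2(P;\mathbb Z_2):z(z+w)=0,\ s^*z=0\}.$$
A degree 2 class with $s^*z=0$ is determined by its restriction to the fibre $K(A',2)$. The cohomology ring of the fibre is a domain, so $z=0$ or $z=w$.

**Conclusion.** Let $\mathcal F$ be the kernel of $\Omega_4(B)\to H_4(P;\mathbb Q)$. Let $\mathcal F_0\subset\mathcal F$ be the image of $\Omega_4^{\rm TopSpin}$, on which the signature is injective. We have shown that $\mathcal F/\mathcal F_0=E^\infty_{2,2}$. This finishes the case $w=0$.

If $w\ne0$, choose $a\in A'$ with $w(a)=1$. Map both $\mathbb{CP}^2$ and the Chern manifold $*\mathbb{CP}^2$ to $P$ through $a\colon\mathbb{CP}^\infty\to K(A',2)$. Their difference $\zeta$ lies in $\mathcal F$, and has signature 0 and Kirby–Siebenmann invariant 1. Thus $\zeta\notin\mathcal F_0$. The only elements of $\mathcal F$ with signature zero are therefore $0$ and $\zeta$, and the Kirby–Siebenmann invariant distinguishes them. ∎

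## 4. Uniqueness

**Theorem 4.1.** *Let $F_0,F_1\subset X$ be $\mathbb Z_2$-surfaces bounded by $K$, and let $f\colon F_0\to F_1$ be a homeomorphism that is the identity on $K$. Then $f$ is realised by an ambient isotopy of $X$ rel boundary if and only if there is an isomorphism of marked lattices $\varphi\colon N(F_0)\to N(F_1)$ with $f^*\rho_1\varphi=\rho_0$.*

This implies injectivity in Theorem C. Indeed, by Lemma 2.1 any $\varphi$ induces an isometry $H^1(F_0;\mathbb Z_2)\to H^1(F_1;\mathbb Z_2)$. For nonorientable surfaces with one boundary circle, every such isometry is induced by a homeomorphism fixing the boundary [GP, Theorem 6.1].

We need the following consequence of Kreck's theory.

**Lemma 4.2.** *Let $W$ be a $B$-bordism rel boundary between compact 4-manifolds $E_0,E_1$ whose maps to $B$ are 2-connected. Suppose that the equivariant intersection form of $E_0$ vanishes on $\ker(\pi_2E_0\to\pi_2B)$. Then the identification of the boundaries extends to a homeomorphism $E_0\to E_1$ that commutes with the maps to $B$ up to homotopy rel boundary.*

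*Proof.* By surgery, make $W\to B$ 2-connected. Let $U\subset W$ be a disjoint union of copies of $S^2\times D^3$, compatible with the $B$-structure, that generate $\ker(\pi_2W\to\pi_2B)$.

Kreck's obstruction $\theta(W)\in l_5(\Lambda)$ consists of the hyperbolic form on $H_2(\partial U;\Lambda)$, its standard lagrangian, and the half-rank summand
$$V=H_3(W\setminus\mathring U,\ \partial U\sqcup E_0;\Lambda).$$
If $\theta(W)$ is elementary, then $W$ is $B$-bordant rel boundary to an $s$-cobordism [K2, Theorem 4].

An element of $V$ has boundary $(v,v_0)\in H_2(\partial U;\Lambda)\oplus\pi_2(E_0)$. The class $v_0$ is homologous in the universal cover of $W$ to a class supported over $U$, so it dies in $\pi_2(B)$. Boundaries of relative 3-cycles have zero intersection in $\partial(W\setminus\mathring U)$. Hence $\lambda(v,v')=\pm\lambda(v_0,v_0')=0$.

The involution on $\Lambda$ is trivial, so $\lambda(v,v)=2\mu(v)$, and the quadratic refinement $\mu$ also vanishes on $V$. Thus $V$ is a lagrangian and $\theta(W)$ lies in $L_5(\Lambda)$. This group is zero [Wa, Theorem 13A.1], and $\operatorname{Wh}(G)=0$. So $\theta(W)$ is elementary. The $s$-cobordism theorem for finite fundamental groups [FQ, Theorem 7.1A] finishes the proof. ∎

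*Proof of Theorem 4.1.* Necessity follows from the naturality of $\rho$.

For sufficiency, (3) extends $\varphi$ to an equivariant isometry $L_0^*\to L_1^*$ commuting with $p_*$ and $\partial$. Use it to identify both $L_i$ with a single $L$. By Lemma 2.1(c), the maps $u$ agree. Identify $F_0$ and $F_1$ with a single $F$ using $f$. Then the maps $\rho$ agree on $N$, and hence on $J$.

**Step 1: gluing.** Let $S_i\to F_i$ be the normal circle bundle of $F_i$ in $\Sigma_i$. Then $\partial\widetilde E_i$ is the union of $S_i$ and the exterior of $K$ in $Y$. Stretching a collar of $S_i$ radially gives an equivariant map $\beta_i\colon\widetilde E_i\to\Sigma_i$. It is the bundle projection on $S_i$, and a homeomorphism onto $\Sigma_i\setminus F_i$ elsewhere. We make the same choices over $Y$ for both $i$.

There is an isomorphism $g\colon S_0\to S_1$ of $O(2)$-bundles that covers $f$ and is the identity over $K$. It exists over the 1-skeleton because both bundles have first Stiefel–Whitney class $w_1(F)$. The obstruction on the 2-cell is $\pm(e(F_1)-e(F_0))/2$, which vanishes by (1). The map $g$ is equivariant, since $T$ acts on the fibres by $-1$. Put
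$$\widetilde M=\widetilde E_0\cup_{\mathrm{id}\cup g}-\widetilde E_1,\qquad M=\widetilde M/G,\qquad C=Y\cup F,\qquad Z=\Sigma_0\cup_C\Sigma_1 .$$
The maps $\beta_i$ combine to an equivariant map $\beta\colon\widetilde M\to Z$. The space $Z$ does not depend on $g$.

**Step 2: a map to $\mathcal K(L)$.** Let $\kappa_i\in H^2_G(\Sigma_i,*;L)=\operatorname{Hom}_G(L,L)$ be the identity. We claim that $\kappa_0|_C=\kappa_1|_C$. By Lemma 2.1(a), it suffices to check this after applying any equivariant map $L\to\mathbb Z_-$ or $L\to\Lambda$ to the coefficients.

A map to $\mathbb Z_-$ is an element $x\in J$. We have $H^1_G(K,*;\mathbb Z_-)=0$ and $H^2_G(Y,*;\mathbb Z_-)\subset H^2(Y)$. By Mayer–Vietoris, $H^2_G(C,*;\mathbb Z_-)$ therefore injects into $H^2(Y)\oplus H^1(F;\mathbb Z_2)$. Both restrictions have image $(\partial x,\rho(x))$.

A map to $\Lambda$ is an element $x\in L^*$, and $H^2_G(-;\Lambda)=H^2(-;\mathbb Z)$. The two restrictions to $C$ agree on $Y$, so their difference lies in the image of $H^2(F,K;\mathbb Z)=\mathbb Z_2$. We may thus multiply $x$ by an odd integer and assume that $x\in L=H^2(\Sigma_i,Y)$. Both restrictions are then the image of $u(x)\in H^2(F,K;\mathbb Z)$.

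This proves the claim. Fix a class $\kappa\in H^2_G(Z;L)$ extending both $\kappa_i$. It gives maps
$$M\simeq\widetilde M_{hG}\to Z_{hG}\to\mathcal K(L).$$
We use the same names for classes on $\mathcal K(L)$ and their pullbacks.

**Step 3: the rational fundamental class.** Since $H_4(C)=0$, a class in $H_4(Z)$ is determined by its local degrees on the two sets $\Sigma_i\setminus C$. So $\beta_*[\widetilde M]$ is the image of $[\Sigma_0\cup_Y-\Sigma_1]$. As $Y$ is a rational homology sphere, for $x,y\in L^*=H^2(K(L,2))$ we get
$$\langle xy,[\widetilde M]\rangle=x\cdot y-x\cdot y=0 .$$
These products span $H^4(K(L,2))$. Hence $[M]$ maps to zero in $H_4(\mathcal K(L);\mathbb Q)$. For $x,y\in J$ the product $xy$ is an untwisted integral class, so also
$$\langle\bar x\bar y,[M]\rangle=0\qquad(x,y\in J).\tag{5}$$
All of this holds for every choice of $g$.

**Step 4: the two obstructions to a $B$-structure.** These are $t^2+\bar x_1$ and $w_2(M)+\bar\omega$ in $H^2(M;\mathbb Z_2)$.

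By (2) and (4), the class $t^2+\bar x_1$ on $(\Sigma_i)_{hG}$ is the image of the equivariant Thom class of $F_i$: both restrict to $t^2$ at $*$ and evaluate as $u$ on $L$. In the same way, $\bar\omega$ is the pullback of $w_2(X)$. So both obstructions vanish on each of $E_0$ and $E_1$.

Let $\pi\colon\partial E_0\to F/K$ project the circle bundle and collapse the knot exterior. Since $t$ is nonzero on the circle fibre, Leray–Hirsch gives
$$H^1(\partial E_0;\mathbb Z_2)=\langle t\rangle\oplus\pi^*H^1(F,K;\mathbb Z_2).$$
The Mayer–Vietoris coboundary $\delta$ kills $t$. So each obstruction has the form $\delta\pi^*a$ with $a\in H^1(F,K;\mathbb Z_2)$. On the circle bundle, $\bar x$ restricts to $\rho(x)t$. Hence
$$\langle\delta\pi^*a\cup\bar x,[M]\rangle=a\cdot\rho(x)\qquad(x\in J).\tag{6}$$

**Step 5: choosing $g$ so that $t^2+\bar x_1=0$.** Write $t^2+\bar x_1=\delta\pi^*a$. Choose disjoint one-sided circles $c_1,\dots,c_h$ in the interior of $F$ that form a basis of $H_1(F;\mathbb Z_2)$. Lift $c_j$ to a section $\hat c_j\subset S_0$. Choose mod 2 chains $D_0\subset\widetilde E_0$ and $D_1\subset\widetilde E_1$ bounded by $\hat c_j$ and $g(\hat c_j)$. Since $t=0$ on $\widetilde M$,
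$$a(c_j)=\langle\bar x_1,\beta_*(D_0+D_1)\rangle .$$

Let $r_j$ be the automorphism of $S_1$ that rotates the fibres by the angle $\pi$ over $c_j$, with the angle tapering to $0$ at the boundary of a thin Möbius neighbourhood. This is well defined: the bundle is orientable over the Möbius band minus its core, and rotation by $\pi$ needs no orientation. Replacing $g$ by $r_jg$ replaces $g(\hat c_j)$ by the antipodal section, and leaves the other $g(\hat c_k)$ unchanged.

The total space of $S_1|_{c_j}$ is a Klein bottle. A section and its antipode are disjoint one-sided curves in it, so their mod 2 classes differ by a fibre. We may therefore replace $D_1$ by $D_1+R+\Delta$, where $R$ is a chain in the Klein bottle and $\Delta\subset\widetilde E_1$ is bounded by a fibre.

The chain $\beta(R)$ lies in a circle and contributes nothing. The cycle $\beta(\Delta)$ is homologous to $\Delta$ capped off by a normal disc, so $u$, and hence $\bar x_1$, takes the value 1 on it. Thus $r_j$ changes $a(c_j)$ and no other $a(c_k)$. We can therefore choose $g$ with $a=0$.

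**Step 6: the second obstruction vanishes.** Write $w_2(M)+\bar\omega=\delta\pi^*a$. For $x\in J$, equation (6), Wu's formula and (5) give
$$a\cdot\rho(x)=\langle\bar x^2+\bar\omega\bar x,[M]\rangle=0 .$$
Since $\rho$ is onto, $a=0$.

**Step 7: surgery.** By Steps 5 and 6, the map $M\to\mathcal K(L)$ lifts to a $B$-structure on $M$. Its fundamental class vanishes in $H_4(P;\mathbb Q)=H_4(\mathcal K(L);\mathbb Q)$ by Step 3. Each $E_i$ has the same signature and Kirby–Siebenmann invariant as $X$, so both invariants vanish for $M$. By Proposition 3.1, $E_0$ and $E_1$ are $B$-bordant rel boundary.

The map $\pi_2(E_i)\to\pi_2(B)=A\subset L$ is induced by the inclusion $\widetilde E_i\subset\Sigma_i$. It is onto by Lemma 2.1(d). It preserves intersection numbers, so the equivariant intersection form vanishes on its kernel. Lemma 4.2 gives a homeomorphism $E_0\to E_1$ whose lift extends $\mathrm{id}\cup g$ and commutes with the maps to $A$.

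This lift descends through the $\beta_i$ to an equivariant homeomorphism $\Sigma_0\to\Sigma_1$. It induces the identity on $A$, and hence on $L$. Its quotient is a homeomorphism of $X$ that extends $f$, fixes $\partial X$, and acts trivially on $Q=p_*L$. Since $\partial X=S^3$, such a homeomorphism is isotopic to the identity rel boundary. This is the relative form [OP, Corollary C] of the Perron–Quinn theorem; for $X=D^4$ it is the Alexander trick. ∎

**Remark.** The choice of $f$ matters. For $\#^hU_+$, the isometries of $N=\mathbb Z^h$ act mod 2 by permutations. If $h\ge6$, the Dehn twist about a curve in the class $c_1+\dots+c_6$ preserves the Guillou–Marin form but does not permute the $c_j$, so it does not extend over $S^4$. The method of [COP] extends every homeomorphism preserving that form. This explains why it stops at $h=5$.

## 5. Existence

For an even lattice $\Gamma$, the group $\Gamma^*/\Gamma$ carries the quadratic form $q(x)=x\cdot x\in\mathbb Q/2\mathbb Z$. We use two results about it.

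*Milgram's formula* [MH, Appendix 4] states that
$$\sum_{x\in\Gamma^*/\Gamma}e^{\pi iq(x)}=|\Gamma^*/\Gamma|^{1/2}e^{\pi i\sigma(\Gamma)/4}.$$

*Nikulin's theorem* [Ni, Corollary 1.9.4 and Theorem 1.14.2] concerns an even indefinite lattice $\Gamma$ of rank $r\ge3$ satisfying two conditions:

- For each odd prime, the corresponding primary part of $\Gamma^*/\Gamma$ needs at most $r-2$ generators.
- The 2-primary part needs fewer than $r$ generators, or it has an orthogonal summand $\mathbb Z_2^2$ on which $q$ takes integer values.

If $\Gamma'$ is even with the same rank and signature, then every isometry between the discriminant quadratic forms is induced by an isometry $\Gamma\to\Gamma'$.

**Lemma 5.1.** *Two indefinite marked lattices with the same rank $r$ and the same signature are isomorphic, provided that $\max(b,r-b)\ge3$ and $H_1(Y)$ can be generated by $r-2$ elements.*

*Proof.* Refine the form on $\mathcal D$ to a quadratic form $q_0$. On $Q/2Q$ take $q_0(a)=a\cdot a/2\in\mathbb Q/2\mathbb Z$, and on $H_1(Y)$ take the unique refinement.

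Let $\Gamma\subset N$ be the index two sublattice of vectors of even square, and put $D=\Gamma^*/\Gamma$. Let $z\in D$ generate $N/\Gamma$. Then $q(z)=1$ and $z^\perp/\langle z\rangle=N^*/N$, which $\eta$ identifies with $\mathcal D$.

Each $d\in\mathcal D$ has two lifts to $z^\perp$. Their $q$-values differ by 1 and are congruent to $q_0(d)$ mod 1. So exactly one lift $\iota(d)$ has $q(\iota(d))=q_0(d)$. This uniqueness makes $\iota$ a homomorphism, and hence an isometric embedding. Thus
$$D=\iota(\mathcal D)\perp D_0,\qquad D_0=\{0,z,y,y+z\},\qquad y\cdot z=\tfrac12 .$$

Here $q(y+z)=q(y)$, so the Gauss sum of $D_0$ is $2e^{\pi iq(y)}$. By Milgram's formula, $q(y)$ is determined by $q_0$ and $\sigma(N)$. Whether $2y$ equals $0$ or $z$ is then determined by $q(2y)=4q(y)$. So for our two marked lattices there is an isometry $D\to D'$ respecting $z$ and $\iota$.

Nikulin's condition at odd primes holds by hypothesis. The 2-primary part of $D$ needs at most $b+2$ generators, which is fewer than $r$ if $r-b\ge3$. Otherwise $b\ge3$. Then $Q/2Q$ contains a nonsingular alternating plane, which gives the required summand.

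So $D\to D'$ is induced by an isometry $\Gamma\to\Gamma'$. This extends to an isometry $N\to N'$ because it respects $z$, and it preserves the markings because it respects $\iota$. ∎

Now fix a marked lattice $(N,\eta)$ and put $h=\operatorname{rk}N-b$. The mod 2 form on $N/2N$ is nonzero and its radical has dimension $b$, so $h\ge1$. Put $X_n=X\#n(S^2\times S^2)$. We write $V(2)$ for $V$ with its form multiplied by 2.

**Lemma 5.2.** *For all large $n$, there is a $\mathbb Z_2$-surface $F_0\subset X_n$ of genus $h$, bounded by $K$, with $\sigma(N(F_0))=\sigma(N)$.*

*Proof.* Call a surface in some $X_n$ *admissible* if it is bounded by $K$ and its class in $H_2(X_n,\partial X_n;\mathbb Z_2)$ is zero. Put $\varsigma(F)=\sigma(X)+\sigma(K)-e(F)/2$.

The exterior of an admissible nonorientable surface has $H_1=\mathbb Z_2$. Surgery on finitely many circles in the exterior kills the commutator subgroup. With suitable framings, these surgeries change $X_n$ only by adding copies of $S^2\times S^2$. The result is a $\mathbb Z_2$-surface with the same $h$ and $e$. By (1), it suffices to find an admissible nonorientable surface of genus $h$ with $\varsigma=\sigma(N)$.

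There is an admissible disc $\Delta$. Indeed, $K$ can be unknotted by passing pairs of parallel strands through one another [Mu]. Each such move is effected by 0-surgery on a Hopf link whose components each encircle one pair. It therefore gives an annulus in $(S^3\times I)\#(S^2\times S^2)$ with even homology class.

*Suppose that $Q$ is odd.* Start with $\Delta\#hU_+$. By (1), it has $\varsigma\equiv b+h\equiv\sigma(N)\pmod2$. We have $X_{n+1}\cong X_n\#\mathbb{CP}^2\#\overline{\mathbb{CP}}{}^2$. Tubing to a conic in one of the two new summands preserves admissibility and genus, and changes $\varsigma$ by $-2$ or $+2$. Repeating this reaches $\sigma(N)$.

*Suppose that $Q$ is even.* Let $N^\circ\subset N^*$ be the preimage of $Q/2Q$ under the marking. Then $N^\circ(2)$ is an even lattice. The odd-order part of its discriminant form is $(H_1(Y),2\ell)$.

After localising at 2, its discriminant group is $\frac12N/N^*\cong\mathbb Z_2^h$, with $q(x/2)=x\cdot x/2$. Since $N$ is odd, this group has an orthogonal basis, on which $q$ takes the values $\pm\frac12$. Milgram's formula gives
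$$\sigma(N)\equiv c_K+\varepsilon_1+\dots+\varepsilon_h\pmod 8,\qquad\varepsilon_i=\pm1,\tag{7}$$
where $c_K$ depends only on $\ell$.

Apply (7) to the lattices of the genus one $\mathbb Z_2$-surfaces obtained from $\Delta\#U_\pm$. It shows that each of $\varsigma(\Delta)+1$ and $\varsigma(\Delta)-1$ is congruent to $c_K+1$ or $c_K-1$. Hence $\varsigma(\Delta)\equiv c_K\pmod 8$. So the surface $\Delta\#U_{\varepsilon_1}\#\cdots\#U_{\varepsilon_h}$ has $\varsigma\equiv\sigma(N)\pmod8$.

Finally, a characteristic class whose square is congruent to the signature mod 16 is represented by an embedded sphere after adding copies of $S^2\times S^2$ [FK]. Apply this to the classes $(2,\pm4)$ in $S^2\times S^2$. Tubing to the resulting spheres, in new summands, changes $\varsigma$ by $\mp8$. Repeating this reaches $\sigma(N)$. ∎

*Proof of surjectivity in Theorem C.* Let $\mathsf H$ be the hyperbolic plane, so that $H_2(X_n)=Q\oplus\mathsf H^n$. Mark $N\oplus\mathsf H(2)^n$ by $\eta$ on the first summand and by $v/2\mapsto v\bmod2$ on the second. For large $n$, Lemmas 5.1 and 5.2 give a $\mathbb Z_2$-surface $F_0\subset X_n$ with this marked lattice.

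By (3), $H_2$ of its branched cover splits as $L'\perp L''$, where $L'$ is built from $(N,\eta)$. The summand $L''$ has the $\Lambda$-basis $\tilde v=(v,v/2)$, where $v$ runs over a hyperbolic basis of $\mathsf H^n$. These classes satisfy
$$\tilde v\cdot\tilde v'=v\cdot v',\qquad\tilde v\cdot T\tilde v'=0 .$$
By Lemma 2.1(c),(d), they lift to $\pi_2$ of the exterior of $F_0$. The lifts form a hyperbolic basis for the equivariant intersection form on their span. Their self-intersection invariants vanish because $\lambda(v,v)=2\mu(v)$.

The group $\mathbb Z_2$ is good, so the sphere embedding theorem splits off from the exterior $n$ copies of $S^2\times S^2$ carrying these classes [FQ; PRT]. Hence
$$(X_n,F_0)\cong(X',F)\,\#\,n(S^2\times S^2),$$
where $X'$ is simply connected and $F$ is a $\mathbb Z_2$-surface bounded by $K$.

Taking orthogonal complements identifies $H_2(X')$ with $Q$, and $H_2$ of the branched cover of $F$ with $L'$. These identifications respect $p_*$ and $\partial$. Also, $X'$ and $X$ have the same Kirby–Siebenmann invariant. Freedman's classification [FQ, §10.1] realises $H_2(X')=Q$ by a homeomorphism $X'\to X$ rel boundary. The image of $F$ has marked lattice $(N,\eta)$. ∎

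**Closed surfaces.** After an ambient isotopy, any two closed surfaces in a closed 4-manifold meet some 4-ball in the same standard disc. Removing this ball does not change their marked lattices. So injectivity follows from the case where $K$ is the unknot, and surjectivity follows by putting the ball back. This completes the proof of Theorem C.

## 6. Consequences

*Proof of Theorem A.* Here $\mathcal D=0$ and $N(F)=H_2(\Sigma)$. A marked lattice is then just an odd unimodular lattice. ∎

*Proof of Corollary B.* The unknotted surfaces realise exactly the diagonal lattices, and every odd indefinite unimodular lattice is diagonal [MH]. If $F$ is smooth then so is $\Sigma$, and a definite form on $\Sigma$ is diagonal by Donaldson's theorem [Do]. This proves part 1. For part 2, the only odd positive definite unimodular lattices of rank $h\le11$ are $\mathbb Z^h$ and, when $h\ge9$, $E_8\oplus\mathbb Z^{h-8}$ [CS, Chapter 16]. ∎

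*Proof of Corollary D.* By (1), the inequality says that $N(F)$ is indefinite. Apply Lemma 5.1 and Theorem C. ∎

*Proof of Corollary E.* By Theorem C, $K$ bounds a $\mathbb Z_2$-surface of genus $h$ in $D^4$ exactly when $\ell$ is the discriminant form of an odd lattice of rank $h$. Since $n$ is odd, the lattices $\langle\pm n\rangle$ give the first sentence of part 2. The converse for square-free $n$ is the Murakami–Yasuhara obstruction [MY], which holds for locally flat surfaces [GiL, §9].

For part 1, let a generator have self-linking $a/n$, with $a$ prime to $n$. Choose $\varepsilon=\pm1$ with $\varepsilon n\equiv1\pmod4$. By Dirichlet's theorem there is an odd prime $m\equiv\varepsilon a\pmod n$ whose class mod 4 satisfies $\left(\frac{-1}{m}\right)=\left(\frac{\varepsilon a}{n}\right)$. Quadratic reciprocity gives
$$\left(\frac{-\varepsilon n}{m}\right)=\left(\frac{-1}{m}\right)\left(\frac{m}{n}\right)=1 .$$
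So $ml-k^2=\varepsilon n$ for some integers $k,l$. The lattice with matrix $\left(\begin{smallmatrix}m&k\\k&l\end{smallmatrix}\right)$ is odd, and its discriminant group has order $n$. The second dual basis vector has square $m/(\varepsilon n)\equiv a/n$. It therefore generates the discriminant group, and the discriminant form is $\ell$. ∎

Torus knots and two-bridge knots have cyclic Alexander modules, so $H_1(Y)$ is cyclic for them. For a prime $q\equiv3\pmod4$, the knot $T_{q,q+1}$ has determinant $q$, and every nonsingular linking form on $\mathbb Z/q$ is $\langle\pm1/q\rangle$. This justifies the examples in the introduction.
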